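\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\Bbbk}
\newcommand{\bO}{\mathbb O}
\newcommand{\bD}{\mathbb D}
\newcommand{\bL}{\mathbb L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bw}{\mathbf w}
\newcommand{\bv}{\mathbf v}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\Lotimes}{\otimes^{L}}
\DeclareMathOperator{\Hom}{Hom}
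\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\epi}[2]{\begin{quotation}\small\itshape #1\par\hfill --#2\end{quotation}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\Large\bf Tensor product algebras, quiver flags and link spectra}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
Webster proved that his link invariant for $\fsl_2$ is Khovanov homology, with Khovanov's homological degree equal to the sum of his two gradings. We lift this picture to the sphere spectrum and extend the lift to minuscule representations of every simple Lie algebra. To a labeled link we attach a finite spectrum, together with a filtration of its cochains whose associated graded computes Webster's homology. The pair is a link invariant and takes split unions to smash products. The filtration splits rationally in simply-laced types, and for $\fsl_2$ the integral cohomology of the spectrum is Khovanov homology. The construction uses sheaves of spectra on spaces of quiver representations, which in types $B$ and $C$ are partly quaternionic.
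\end{quote}}
\bigskip

\section{Introduction}

\epi{Only connect!}{E. M. Forster (1910)}

Khovanov homology has been generalized in two directions that have had little contact. One changes the Lie algebra. Webster \cite{Web17} attached a bigraded homology $\cK_\fg$ to links labeled by representations of any simple Lie algebra $\fg$. The main theorem of \cite{Web16} says that for $\fg=\fsl_2$ and the label $\C^2$ this is Khovanov homology over any field, and that Khovanov's homological degree is the sum of Webster's two gradings. Mackaay and Webster \cite{MW} extended the comparison to $\fsl_N$. LePage and Shende \cite[\S1]{LeS} record that Webster's theorem holds over $\Z$, and use it to identify Aganagic's invariant.

The other direction changes the coefficients. Lipshitz and Sarkar \cite{LiS} and Hu, Kriz and Kriz \cite{HKK} realized Khovanov homology as the cohomology of a spectrum. Their constructions start from the cube of resolutions and have been hard to carry to other Lie algebras. In type $A$ there are versions for matched diagrams \cite{JLS}, at large primes \cite{HKS}, and in twisted equivariant cohomology \cite{Kit}; see also \cite{DGLM}. We know of no earlier lift to the sphere spectrum in any other type.

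Our aim is to do both at once. The starting point is the geometry of \cite[\S3]{Web16}, where the algebras behind $\cK_{\fsl_2}$ appear as Ext-algebras of sheaves on Grassmannians. In such a model, the sum of the two gradings is simply cohomological degree. We use sheaves of spectra in a model of this kind for general $\fg$.

In Section \ref{sec:alg} we show that the complex attached to a trivial tangle has no self-extensions of positive total degree. In Section \ref{sec:geo} we deduce that it lifts uniquely to a sheaf of spectra. In Section \ref{sec:link} we cut a link into two trivial tangles and take the mapping spectrum between the two lifts. Let $\cX_\fg(K)$ be its Spanier--Whitehead dual.

\begin{theorem}\label{main}
Let $\fg$ be a simple Lie algebra and $K$ an oriented link labeled by minuscule representations. Then $\cX_\fg(K)$ is a finite spectrum, and its integral cochain complex carries a finite filtration $\mathsf W$. Up to suspension and reindexing, the pair $(\cX_\fg(K),\mathsf W)$ is an invariant of $K$. It has the following properties.
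\begin{enumerate}
\item For every field $\K$,
\[H^{i+j}\big(\gr^{\mathsf W}_jC^*(\cX_\fg(K);\K)\big)\cong\cK_\fg^{i,j}(K;\K).\]
Thus there is a spectral sequence from Webster's homology to $H^*(\cX_\fg(K);\K)$, and all its pages are link invariants.
\item $\cX_\fg(K\sqcup K')\simeq\cX_\fg(K)\wedge\cX_\fg(K')$, compatibly with $\mathsf W$.
\item If $\fg$ is simply laced, the spectral sequence degenerates in characteristic $0$.
\item If $\fg=\fsl_2$, it degenerates over every field, and
\[H^n(\cX_{\fsl_2}(K);\Z)\cong\bigoplus_q\Kh^{n,q}(K;\Z).\]
\end{enumerate}
\end{theorem}

All these identifications are up to an overall shift, which (1) can be used to fix. Besides type $A$, the theorem covers the spin representation in type $B$, the vector representation in type $C$, the vector and half-spin representations in type $D$, and the minuscule representations of $E_6$ and $E_7$. Parts (1) and (4) together contain \cite[Theorem 1.1]{Web16}. We use that theorem to prove (4), and do not give a new proof of it.

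The spectra carry Steenrod operations that a wedge of Moore spectra does not. The next corollary follows by an argument of Lawson, Lipshitz and Sarkar \cite{LLS}.

\begin{corollary}\label{sq}
For each $k\ge1$, the operation $Sq^k$ is nonzero on the cohomology of $\cX_{\fsl_2}$ of a split union of $k$ trefoils.
\end{corollary}

One would like the theorem for all labels, with degeneration in all cases, and we fall short of this. Minuscule labels are needed for the vanishing in Lemma \ref{small} and for finiteness. We do not know whether the spectral sequence degenerates in positive characteristic for general $\fg$, or rationally in types $B$ and $C$. The internal grading appears as a filtration on cochains, not as a wedge decomposition, and we do not compare $\cX_{\fsl_2}$ with the spectrum of \cite{LiS}.

\section{Tensor product algebras}\label{sec:alg}

\epi{Art is limitation; the essence of every picture is the frame.}{G. K. Chesterton (1908)}

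Write $\langle\al_i,\al_i\rangle=2d_i$, with $d_i=1$ for short roots. If $\fg$ has a minuscule weight, then every $d_i$ is $1$ or $2$, and every minuscule weight is a fundamental weight $\omega_i$ with $d_i=1$. The dual of $\la$ is $\la^*$. Modules are graded. We write $\Ext^{i,j}$ for extensions of homological degree $i$ that raise internal degree by $j$, and call $i+j$ the {\bf total degree}. A {\bf shift} may change both gradings.

\subsection{Red and black words}

We treat Webster's red strands as extra vertices of the Dynkin diagram, following the idea of \cite{Web19}. The {\bf black letters} are the nodes of the diagram. A {\bf red letter} carries a minuscule label $\omega_i$ and is joined to the node $i$ by a simple edge. Fix a finite set of red letters and a multiplicity for each black letter. We consider the words with these multiplicities in which each red letter occurs once.

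Let $R$ be the Khovanov--Lauda--Rouquier algebra \cite{KL,Rou} over $\Z$ on these words, modulo the dots on red strands, which are central. For adjacent black letters, its polynomials $Q_{ij}$ are $\pm y_i\pm y_j$ if $d_i=d_j$, and $\pm y_i^2\pm y_j$ if $d_i<d_j$. The signs can be changed by rescaling generators, since the graph is a tree. The algebra $R$ has the usual basis, given by a reduced permutation diagram times a monomial in the black dots.

Put $P_\bw=Re_\bw$ for a word $\bw$. Placing diagrams side by side gives an exact induction product $\star$, with $P_\bv\star P_\bw=P_{\bv\bw}$. The words of $M\star N$ are the shuffles of those of $M$ and $N$.

A word is {\bf violating} if its first letter is black. Let $\bar R$ be the quotient of $R$ by the violating idempotents, and put $\bar P_\bw=\bar Re_\bw$. The algebra $\bar R$ is a quotient of a cyclotomic algebra of the enlarged diagram, so it is finite dimensional over every field \cite{KK}. The next lemma is a form of the exact sequence of Kang and Kashiwara \cite{KK}.

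\begin{lemma}\label{res}
The module $\bar P_\bw$ is free of finite rank over $\Z$. It has a finite projective resolution over $R$ with zeroth term $P_\bw$. The other terms are sums of shifts of modules $P_\bv$, where $\bv$ is violating and has its red letters in the same order as $\bw$.
\end{lemma}

\begin{proof}
Suppose the lemma holds for $M=\bar P_\bw$. For any letter $a$, the module $\bar P_{\bw a}$ is the largest quotient of $M\star P_a$ with no violating words. If $a$ is red, this is $M\star P_a$ itself, and we are done.

Let $a$ be black, so that $P_a=\Z[z]$. In a violating word of $M\star P_a$, the first letter must come from $P_a$. By the Mackey filtration, the violating part of $M\star P_a$ is a shift of $P_a\boxtimes M$. Adjunction gives a homogeneous $\Z[z]$-linear map
\[\rho\colon P_a\star M\to M\star P_a\]
with cokernel $\bar P_{\bw a}$. Both sides are free of the same finite rank over $\Z[z]$. Over any field the cokernel is finite dimensional, so $\rho$ is injective over every field. Hence $\rho$ is injective and its cokernel is free of finite rank over $\Z$. Lift $\rho$ to resolutions and take the cone.
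\end{proof}

For an ordering $\sigma$ of the red letters, let $e_\sigma$ be the sum of the idempotents of the words with that ordering. If $\sigma'$ differs from $\sigma$ by an adjacent transposition, put
\[T^\sigma=e_\sigma\bar Re_\sigma,\qquad \mathfrak B=e_{\sigma'}\bar Re_\sigma,\qquad \mathbb B=\mathfrak B\Lotimes_{T^\sigma}-.\]
These are integral forms of Webster's tensor product algebra, braiding bimodule and braiding functor. Indeed, without the violating relation his algebra and bimodule satisfy the relations of $R$ and are spanned by the standard basis. They are therefore $e_\sigma Re_\sigma$ and $e_{\sigma'}Re_\sigma$. By Lemma \ref{res}, passing to $\bar R$ kills only diagrams that factor through a violating word with ordering $\sigma$, and these vanish in Webster's quotient. Up to renaming red letters, $T^\sigma$ depends only on the sequence of labels.

Send a perfect complex $M$ over $T^\sigma$ to $\bar Re_\sigma\Lotimes_{T^\sigma}M$. By Lemma \ref{res}, this is a perfect complex over $R$. The same lemma gives $\RHom_R(\bar P_\bw,N)=e_\bw N$ for every complex $N$ of $\bar R$-modules. Thus the functor is fully faithful, and we omit it from the notation. For $M'$ over $T^{\sigma'}$, we likewise obtain a natural isomorphism
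\begin{equation}\label{braid}
\RHom_R(M',M)\cong\RHom_{T^{\sigma'}}(M',\mathbb BM).
\end{equation}

The image of the functor consists of the complexes that are built from the $P_\bw$ with ordering $\sigma$ and have no violating words in their cohomology. To see this, take such a complex $N$. Lemma \ref{res} gives a triangle $N'\to N\to N''$, with $N''$ in the image and $N'$ built from violating projectives. The cohomology of $N'$ then has no violating words, so $\Hom(N',N')=0$ and $N'=0$.

It follows that $\star$ restricts to a product on complexes over the algebras $T^\sigma$. This is Webster's standardization functor.

\subsection{Cups and crossings}

The weight of a word is the sum of its red labels minus the sum of its black roots. Let $\fF_i$ be the induction functor that adds the letter $i$ at the right, and let $\fE_i$ be its right adjoint, which removes it. Both are exact. We use the following results of Webster, valid over any field $\K$.

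\medskip
\noindent{\bf (W1)} \cite[\S\S4--5]{Web17}. For one red letter with label $\la$, there is one simple module $S_\mu$ for each weight $\mu$ of the representation. It is projective, and with self-dual gradings $\fF_iS_\mu=S_{\mu-\al_i}$ whenever $\al_i^\vee(\mu)=1$. In general, $T^\sigma$ is quasi-hereditary with a duality fixing the simple modules, and its standard modules are the $\star$-products of the $S_\mu$. There is an exact sequence
\[0\to(\fF_iM)\star N\to\fF_i(M\star N)\to M\star\fF_iN\to0,\]
whose first map has degree $\langle\al_i,\nu\rangle$ if $N$ has weight $\nu$.

\medskip
\noindent{\bf (W2)} \cite[\S\S6--8]{Web17}. An oriented tangle $\tau$ with minuscule labels defines a functor $\Phi(\tau)$ between bounded derived categories. Up to isomorphism and shift, it depends only on the isotopy class of $\tau$. These functors respect composition, commute with the $\fE_i$, and carry juxtaposition of tangles to $\star$. A positive crossing acts by $\mathbb B$, which is an equivalence. A cup sends $\K$ to a self-dual simple module $L_\la$, of weight $0$ for the labels $(\la,\la^*)$, which is killed by all the $\fE_i$. Up to shift, the cap functor is both left and right adjoint to the cup functor. For a link, $\cK_\fg(K;\K)$ is the cohomology of $\Phi(K)(\K)$.
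\medskip

By (W1), the global dimension of $T^\sigma\otimes\K$ is bounded independently of $\K$. A high syzygy of a finitely generated $T^\sigma$-module is therefore free over $\Z$ with projective reductions, hence projective. So every such module is perfect, and $\mathbb B$ preserves perfect complexes over $\Z$.

Call a complex over $T^\sigma$ {\bf invariant} if the $\fE_i$ kill it, that is, if the words in its cohomology all end in a red letter. For invariant complexes, the natural map
\begin{equation}\label{kun}
\RHom(M_1,M_2)\Lotimes\RHom(N_1,N_2)\to\RHom(M_1\star N_1,M_2\star N_2)
\end{equation}
is an isomorphism. Indeed, consider a shuffle of a word that ends in red with a word that begins in red. If all red letters of the first word precede those of the second, the shuffle is the concatenation. So \eqref{kun} follows from the adjunction between induction and restriction.

\subsection{Trivial tangles}

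Call a finite dimensional bigraded vector space {\bf small} if it lives in bidegrees $(i,j)$ with $0\le i\le-j$, and its part with $j=0$ is a line. Tensor products of small spaces are small.

\begin{lemma}\label{small}
Over any field, $L_\la$ is the only invariant simple module of weight $0$ for the labels $(\la,\la^*)$, up to shift. There is a word $\bw$, independent of the field, with $\dim e_\bw L_\la=1$. The space $\Ext(L_\la,L_\la)$ is small.
\end{lemma}

\begin{proof}
The standard modules of weight $0$ are $\Delta_\mu=S_\mu\star S_{-\mu}$, where $\mu$ runs over the weights of $\la$. Let $\nabla_\mu$ be their duals. For the lowest weight $\mu_0$, the second factor has no black letters. So $\Delta_{\mu_0}$ is a projective module $T^\sigma e_\bw$, with $\bw$ independent of the field.

If $\mu\ne\mu_0$, choose $i$ with $\al_i^\vee(\mu)=1$. Then (W1) gives an exact sequence
\[0\to\Delta_{\mu-\al_i}\to\fF_i(S_\mu\star S_{\al_i-\mu})\to\Delta_\mu\to0,\]
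whose first map has degree $d_i$. Let $L$ be an invariant simple module. By adjunction the middle term has no extensions with $L$, so
\[\Ext^{a+1,\,b-d_i}(\Delta_\mu,L)\cong\Ext^{a,b}(\Delta_{\mu-\al_i},L).\]
Since $L\neq0$, these groups cannot all vanish. Hence $L$ is the head of $\Delta_{\mu_0}$, which proves the first two claims.

It also follows that $\Ext(\Delta_\mu,L_\la)$ is a line in bidegree $(h,-\sum_kd_{i_k})$, where $\mu-\mu_0=\al_{i_1}+\dots+\al_{i_h}$. By duality the same holds for $\Ext(L_\la,\nabla_\mu)$. Since the algebra is quasi-hereditary, $\RHom(L_\la,L_\la)$ has a finite filtration with subquotients
\[\RHom(L_\la,\nabla_\mu)\otimes\RHom(\Delta_\mu,L_\la).\]
This is a line in bidegree $(2h,-2\sum_kd_{i_k})$, and every $d_i$ is at least $1$.
\end{proof}

The next observation lets us pass from fields to $\Z$.

\begin{lemma}\label{int}
Let $C$ be a complex of graded abelian groups with finitely generated total cohomology. Suppose that $H(C\Lotimes\K)$ is a shift of a small space for every field $\K$. Then one shift of $C$ makes all these spaces small. After this shift, $C$ has no cohomology in positive total degree. Moreover $H^{0,0}(C)\cong\Z$, and a generator spans $H^{0,0}(C\Lotimes\K)$ for every $\K$.
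\end{lemma}

\begin{proof}
Over any field, the Euler characteristic in the highest occupied internal degree is $\pm1$. That degree is therefore the highest one with nonzero Euler characteristic, which does not depend on the field. In that degree $C$ has one-dimensional cohomology over every field, so it is a shifted copy of $\Z$. This fixes the shift. The vanishing follows from the universal coefficient theorem.
\end{proof}

A {\bf trivial tangle} is a tangle obtained by applying a braid to a row of unnested cups.

\begin{proposition}\label{Ltau}
For each labeled trivial tangle $\tau$ there is a perfect complex $L_\tau$ over $\Z$ such that $L_\tau\Lotimes\K$ is a shift of $\Phi(\tau)(\K)$ for every field $\K$. It is invariant, and is unique up to isomorphism and shift. Its self-extensions are small over every field, and vanish in positive total degree over $\Z$.
\end{proposition}

\begin{proof}
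For one cup, take a graded $T^\sigma$-stable lattice in the rational module $L_\la$. Its reductions are invariant and have one-dimensional $e_\bw$-part, so they are simple by Lemma \ref{small}. For a row of cups, take the $\star$-product of these lattices. Its self-extensions over a field are small by \eqref{kun}.

The full twist fixes a row of cups up to isotopy. So any $\tau$ is obtained from such a row by a positive braid, and we apply the corresponding functors $\mathbb B$. Over a field these are equivalences, so the self-extensions stay small. Lemma \ref{int} gives the vanishing over $\Z$.

If $M$ and $M'$ are two candidates, apply Lemma \ref{int} to $\RHom(M,M')$. Over each field, the generator is a nonzero multiple of an isomorphism. It is therefore an isomorphism.
\end{proof}

By uniqueness, $\mathbb BL_\tau\cong L_{s\tau}$ for a positive crossing $s$, and $L_\tau\star L_{\tau'}\cong L_{\tau\otimes\tau'}$, up to shift. Let $\bar\tau$ be the reflection of $\tau$ in a horizontal plane. By (W2), $\Phi(\bar\tau)$ is right adjoint to $\Phi(\tau)$ up to shift. Hence, if $\tau_1$ and $\tau_2$ have the same labeled ends,
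\begin{equation}\label{K}
\cK_\fg(\bar\tau_1\tau_2;\K)\cong H\big(\RHom(L_{\tau_1},L_{\tau_2})\Lotimes\K\big).
\end{equation}

\section{The geometry of quiver flags}\label{sec:geo}

\epi{It is an infinite sphere, the centre of which is everywhere, the circumference nowhere.}{Blaise Pascal (1670)}

\subsection{Definitions}

We realize multiple edges by using different division algebras at the two ends, as in the theory of species \cite{DR}. Put $\bD_i=\C$ if $d_i=1$ or $i$ is red, and $\bD_i=\mathbb H$ if $d_i=2$. Let $V_i$ be a $\bD_i$-vector space whose dimension is the multiplicity of the letter $i$. Orient the enlarged diagram, with edges pointing toward the red letters, and put
\[E=\bigoplus_{i\to j}\Hom_{\bD_i\cap\bD_j}(V_i,V_j),\qquad G=\prod_{i\text{ black}}GL_{\bD_i}(V_i).\]

For a word $\bw=w_1\cdots w_n$, consider flags $0=U_0\subset\dots\subset U_n=\bigoplus_iV_i$ of graded subspaces in which $U_k/U_{k-1}$ is a $\bD_{w_k}$-line at the vertex $w_k$. Let $Y_\bw$ be the manifold of pairs $(x,U_\bullet)$ with $x\in E$ and $x(U_k)\subset U_k$ for all $k$. It is a real vector bundle of even rank over a product of complex and quaternionic flag manifolds. Its tangent bundle is filtered by bundles of maps between two tautological lines, and we orient each type of these once and for all.

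The projection $\pi\colon Y_\bw\to E$ is proper. On the topological stack $E/G$ put
\[\cY_\bw=\pi_*\Z\,[\tfrac12\dim_{\mathbb R}Y_\bw].\]

There is also Lusztig's induction product, which we again write $\star$. To form it, pull back an external product to the stack of representations with a stable graded subspace, and push forward along the proper map that forgets the subspace. We include a shift depending only on the dimension vectors, so that $\cY_\bv\star\cY_\bw\cong\cY_{\bv\bw}$.

\subsection{Convolution}

For complex quivers, the following is due to Varagnolo and Vasserot \cite{VV} and Rouquier, and to Maksimau \cite{Mak} over $\Z$. For its use with tensor product algebras, see \cite{Web19}. We go through the argument to cover the quaternionic vertices.

\begin{theorem}\label{conv}
The Ext-algebra of $\bigoplus_\bw\cY_\bw$ on $E/G$ is isomorphic to $R$ as a graded ring. The product $\star$ induces juxtaposition of diagrams.
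\end{theorem}

\begin{proof}
The Ext-algebra is the convolution algebra formed by the equivariant Borel--Moore homology of the spaces $Y_{\bv}\times_EY_\bw$; compare \cite[\S8.6]{CG}. It acts on $\bigoplus_\bw H_G^*(Y_\bw)$. Each summand is a polynomial ring with one generator $y$ for each black line of the flag. On a maximal compact torus of $G$, a complex line has a weight $z$ and $y=z$. A quaternionic line has weights $\pm z$ and $y=z^2$. So $y$ has degree $2d_i$.

Stratify $Y_\bv\times_EY_\bw$ by the relative position of the two flags. By the Bruhat decomposition, which holds over any division ring, there is one stratum for each permutation carrying $\bw$ to $\bv$. Each stratum is an iterated affine bundle of even rank over the flag manifold. Hence the homology is free over the polynomial ring, with one generator for each such permutation.

Compare the dimension of a stratum with $\frac12(\dim Y_\bv+\dim Y_\bw)$. An inversion of two letters $i$ adds $2d_i$. An inversion of adjacent vertices subtracts half the real dimension of the space of maps between their lines. So the generator has the same degree as the corresponding reduced diagram, and the two algebras have the same graded rank. The torus fixes only $0\in E$ and only coordinate flags. The localization theorem and freeness therefore show that the action on polynomials is faithful.

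Now take the manifold of triples $(x,U_\bullet,U'_\bullet)$ whose flags agree away from the $k$th step. If $w_k=w_{k+1}$, it is an $S^2$- or $S^4$-bundle over $Y_\bw$, and its class acts by the divided difference in $y$. If the two letters differ and are not adjacent, it acts by the identity. If they are adjacent, one of the two spaces $Y$ is the transverse zero locus, inside the other, of a section of the bundle of maps between the two lines. The two classes then act by $1$ and by the Euler class of this bundle.

Up to sign, that Euler class is $z_i-z_j$ for two complex black lines, $z_i^2-z_j^2$ if at least one line is quaternionic, and $z_i$ if $j$ is red. These are the polynomials $Q_{ij}$. So the dots and these classes act as in the polynomial representation of $R$ \cite{KL,Rou}.

We obtain a graded homomorphism from $R$ to the Ext-algebra. It is injective over every field, because the polynomial representation of $R$ is faithful over every field. By the equality of graded ranks it is an isomorphism. Finally, by base change, $\star$ takes dots and elementary correspondences to dots and elementary correspondences.
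\end{proof}

\subsection{Sheaves of spectra}\label{sec:lift}

We pass from $R$ to sheaves of spectra in two steps, working with stable $\infty$-categories throughout.

Let $\cA$ be the dg category formed by the $\cY_\bw$ and their summands. Filter each morphism complex by its canonical truncations in degrees $\le j$. This filtration is multiplicative and functorial. By Theorem \ref{conv}, its associated graded is $R$, with the part of degree $j$ placed in cohomological degree $j$.

A {\bf filtered sheaf} $A$ is a perfect filtered module over $\cA$. Forgetting the filtration gives a bounded complex of sheaves on $E/G$. Taking the associated graded gives a perfect complex $\gr A$ over $R$. For two filtered sheaves, the complex $\RHom(A,B)$ of maps between the underlying sheaves has an exhaustive filtration $\mathsf W$, which vanishes for $j\ll0$, and
\begin{equation}\label{gr}
H^{i+j}\big(\gr_j^{\mathsf W}\RHom(A,B)\big)=\Ext^{i,j}_R(\gr A,\gr B).
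\end{equation}
These assertions hold by definition for the objects $\cY_\bw$, and are preserved by shifts, cones and summands.

By a sheaf of spectra on $E/G$ we mean a cartesian sheaf on the simplicial manifold $G^\bullet\times E$, with stalks uniformly bounded below. Postnikov towers of such sheaves converge, since they do on each manifold.

\begin{definition}
A {\bf weighted sheaf} consists of a sheaf of spectra $A$, a filtered sheaf, and an identification of $A\wedge H\Z$ with the complex underlying that filtered sheaf. We require $\gr A$ to be a perfect complex over some $T^\sigma$, and call $A$ a {\bf lift} of $\gr A$. A morphism consists of a map of sheaves of spectra, a filtered map, and a homotopy between their images.

A {\bf weighted spectrum} is a finite spectrum $X$ with a finite filtration of $X\wedge H\Z$.
\end{definition}

Proper pushforward commutes with $-\wedge H\Z$, and the truncation filtration is functorial. So $\star$ is defined on weighted sheaves. By Theorem \ref{conv}, $\gr(A\star B)\cong\gr A\star\gr B$, naturally in $A$ and $B$.

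A map of weighted spectra that is an isomorphism on the associated graded is an equivalence, by the Hurewicz theorem. The same is true of weighted sheaves. Indeed, if $\gr A=0$, then \eqref{gr} shows that the filtered sheaf vanishes, and then so do the stalks of $A$.

\begin{lemma}\label{lift}
Let $A$ and $B$ be weighted sheaves.
\begin{enumerate}
\item The mapping spectrum $\map(A,B)$ is finite, and
\[\map(A,B)\wedge H\Z\simeq\RHom(A\wedge H\Z,B\wedge H\Z).\]
So it is a weighted spectrum, with associated graded given by \eqref{gr}.
\item If $\Ext_R(\gr A,\gr B)$ vanishes in positive total degree, then every element of $\Ext_R^{0,0}(\gr A,\gr B)$ comes from a morphism $A\to B$.
\item A perfect complex $M$ over $T^\sigma$ with no self-extensions of positive total degree has a lift, unique up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $\Ext_R(\gr A,\gr B)$ is finitely generated. Indeed, by Lemma \ref{res}, $\RHom_R(\bar P_\bv,\bar P_\bw)=e_\bv\bar Re_\bw$ has finite rank. By \eqref{gr}, the filtration is finite and $C=\RHom(A\wedge H\Z,B\wedge H\Z)$ is a perfect complex of abelian groups. Suppose it is $c$-connective as a spectrum.

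Put $F(Z)=\map(A,B\wedge Z)$, so that $F(H\Z)=C$. For a finitely generated abelian group $\Pi$, the spectrum $F(H\Pi)=C\Lotimes\Pi$ is $c$-connective. If $Z$ is $d$-connective of finite type, then $F(Z)$ is the limit of $F$ on the Postnikov tower of $Z$. The layers of this tower become more and more connective, so $F(Z)$ is $(c+d)$-connective.

The natural map $F(\mathbb S)\wedge Z\to F(Z)$ is an equivalence for finite $Z$. Apply the connectivity estimate to the quotients of $H\Z$ by its finite skeleta. It shows that the map is an equivalence for $Z=H\Z$ as well. Thus $\map(A,B)=F(\mathbb S)$ is bounded below with finitely generated total homology, and so it is finite.

(2) All graded pieces of $C$ are connective, hence so is each $\mathsf W_jC$. Thus $H^0(\mathsf W_0C)\to H^0(\gr_0C)$ is onto, which gives the filtered map. By (1), $\map(A,B)$ is connective and $\pi_0\map(A,B)=H^0(C)$. This gives the map of sheaves of spectra and the homotopy.

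(3) Uniqueness follows by applying (2) to the identity of $M$.

For existence, represent $M$ by a bounded complex $(P,\delta_1)$ of projective $R$-modules with red ordering $\sigma$. Since $R$ is free over $\Z$, the category $\cA$ has a minimal $A_\infty$-model on its cohomology. To make $P$ a filtered sheaf, it is enough to solve the Maurer--Cartan equation by $\delta_1+\delta_2+\cdots$, with $\delta_r$ of bidegree $(r,1-r)$.

Suppose that $\delta_1,\dots,\delta_{r-1}$ solve it in homological degrees at most $r$. The terms of degree $r+1$ that do not involve $\delta_r$ form a cocycle, with class in $\Ext^{r+1,1-r}(M,M)$. This group has total degree $2$, so it vanishes and we can choose $\delta_r$. The process stops because $P$ is bounded.

Let $N$ be the underlying complex of sheaves. By \eqref{gr}, $\RHom(N,N)$ is connective. Each step of the Postnikov tower of $\mathbb S$ is a square-zero extension \cite[\S7.4.1]{HA}. By patching of modules \cite[\S16.2]{SAG}, the obstruction to lifting a sheaf from the $(n-1)$st stage to the $n$th lies in
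\[\Ext^{n+2}(N,N\Lotimes\pi_n\mathbb S)=0.\]
We obtain a compatible tower of lifts, whose layers are $N\Lotimes\pi_n\mathbb S[n]$. Its limit is a sheaf of spectra $A$ with $A\wedge H\Z\simeq N$.
\end{proof}

\section{Link spectra}\label{sec:link}

\epi{O time, thou must untangle this, not I.}{William Shakespeare, Twelfth Night}

\subsection{Bridge presentations}

By Proposition \ref{Ltau} and Lemma \ref{lift}, the complex $L_\tau$ of a trivial tangle has a lift $\bL_\tau$. Up to isomorphism and shift, it depends only on the isotopy class of $\tau$. Uniqueness gives $\bL_\tau\star\bL_{\tau'}\cong\bL_{\tau\otimes\tau'}$. For trivial tangles with the same labeled ends, define the weighted spectrum
\[X(\tau_1,\tau_2)=\map(\bL_{\tau_1},\bL_{\tau_2}).\]
Writing a link invariant as a space of maps between two trivial tangles goes back to Khovanov \cite{Kho}. Here it means that we only have to lift a few objects and morphisms, and never the functors $\Phi(\tau)$.

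\begin{proposition}\label{moves}
The following are equivalences of weighted spectra, up to shift.
\begin{enumerate}
\item $X(\beta\tau_1,\beta\tau_2)\simeq X(\tau_1,\tau_2)$ for every braid $\beta$.
\item $X(\tau_1',\tau_2\otimes\cup)\simeq X(\tau_1,\tau_2)$, if $\tau_1'$ is a trivial tangle that becomes isotopic to the trivial tangle $\tau_1$ when its last two ends are capped off.
\item $X(\tau_1\otimes\tau_1',\tau_2\otimes\tau_2')\simeq X(\tau_1,\tau_2)\wedge X(\tau_1',\tau_2')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) It is enough to treat a positive crossing $s$. The sheaves $\bL_{s\tau}$ and $\bL_\tau$ live on the same stack $E/G$, with different orderings of the red letters. Normalize $L_{s\tau}=\mathbb BL_\tau$. By \eqref{braid},
\[\RHom_R(L_{s\tau},L_\tau)\cong\RHom(L_{s\tau},L_{s\tau}),\]
which vanishes in positive total degree. By Lemma \ref{lift}(2), the map corresponding to the identity lifts to a morphism $\bL_{s\tau}\to\bL_\tau$. Composing with these morphisms for $\tau_2$ and $\tau_1$ gives
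\[\map(\bL_{s\tau_1},\bL_{s\tau_2})\longrightarrow\map(\bL_{s\tau_1},\bL_{\tau_2})\longleftarrow\map(\bL_{\tau_1},\bL_{\tau_2}).\]
Pass to the associated graded and apply \eqref{braid}. The first arrow becomes the identity. The second becomes the action of $\mathbb B$ on morphisms, which is an isomorphism over every field by (W2), and hence over $\Z$. So both arrows are equivalences.

(2) By (W2), over a field the cap functor is left adjoint to $-\star L_\la$ and sends $L_{\tau_1'}$ to $L_{\tau_1}$, up to shift. Thus $\RHom(L_{\tau'_1},L_{\tau_1}\star L_\la)$ satisfies the hypothesis of Lemma \ref{int}. Let $\eta$ be the generator given by that lemma. Over each field, it is adjoint to an isomorphism $\Phi(\cap)L_{\tau_1'}\to L_{\tau_1}$.

By Lemma \ref{lift}(2), $\eta$ lifts to a morphism $\bL_{\tau_1'}\to\bL_{\tau_1}\star\bL_\cup$. Consider
\[\map(\bL_{\tau_1},\bL_{\tau_2})\to\map(\bL_{\tau_1}\star\bL_\cup,\bL_{\tau_2}\star\bL_\cup)\to\map(\bL_{\tau_1'},\bL_{\tau_2}\star\bL_\cup).\]
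On the associated graded, over any field, the composite is the adjunction isomorphism. So it is an equivalence.

(3) The product $\star$ gives a map from right to left. It is an equivalence by \eqref{kun}.
\end{proof}

Present $K$ as the closure of a labeled braid $\beta$ on $n$ strands. Let $\nu_n$ be $n$ nested cups, and let $\beta$ act on their $n$ left ends. Define $\cX_\fg(K)$ to be the Spanier--Whitehead dual of $X(\nu_n,\beta\nu_n)$. Its cochain complex is $X(\nu_n,\beta\nu_n)\wedge H\Z$, with the filtration $\mathsf W$.

\begin{proof}[Proof of invariance and of Theorem \ref{main}(1), (2)]
By Markov's theorem, we must check conjugation and stabilization.

A braid $\gamma$ on the left ends of $\nu_n$ can be slid around the cups to a braid $\gamma'$ on the right ends, which commutes with $\beta$. So $\gamma^{-1}\nu_n$ and $\gamma'^{-1}\nu_n$ are isotopic, for the appropriate labelings. Proposition \ref{moves}(1) gives
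\[X(\nu_n,\gamma\beta\nu_n)\simeq X(\gamma'^{-1}\nu_n,\beta\nu_n)\simeq X(\nu_n,\beta\gamma'\nu_n)\simeq X(\nu_n,\beta\gamma\nu_n).\]

For stabilization, let $s_n$ cross the strands $n$ and $n+1$. Then
\[X(\nu_{n+1},s_n^{\pm1}\beta\nu_{n+1})\simeq X(s_n^{\mp1}\nu_{n+1},\beta\nu_{n+1}).\]
Apply to both tangles the braid that carries the two middle ends to the far right, in front of the others. The second tangle becomes $\beta\nu_n\otimes\cup$. Capping off the last two ends of the first gives $\nu_n$ with one kink. By Proposition \ref{moves}(2), we obtain $X(\nu_n,\beta\nu_n)$. This proves invariance.

Part (1) is \eqref{gr} combined with \eqref{K}. For part (2), present the split union by two braids side by side. A simultaneous braid moves the inner family of cups to the right of the outer one, and Proposition \ref{moves}(3) applies.
\end{proof}

\subsection{Comparison with Khovanov homology}

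The remaining claims follow from formality. Since lifts are unique, it is enough for a single dg algebra to be formal. No compatibility with crossings or cups is needed.

\begin{lemma}\label{formal}
Let $\Lambda$ be a field or a discrete valuation ring, and suppose that $\cA\otimes\Lambda$ is formal. Then the filtered complex $C^*(\cX_\fg(K);\Lambda)$ is the direct sum of its graded pieces.
\end{lemma}

\begin{proof}
A quasi-isomorphism preserves the truncation filtration, so we may give $\cA\otimes\Lambda$ the zero differential. Its filtration is then split by the grading. Every perfect graded complex thus has a split filtered lift, and the morphism complexes between split lifts are split. The filtered parts of the proof of Lemma \ref{lift} work over $\Lambda$. They show that the filtered sheaf of $\bL_\tau$, tensored with $\Lambda$, is isomorphic to the split lift of $L_\tau\Lotimes\Lambda$.
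\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
When $\fg$ is simply laced, the maps $Y_\bw\to E$ are algebraic and defined over $\Z$. By the stratification in the proof of Theorem \ref{conv}, the $p$-adic Ext-groups between the $\cY_\bw$ are pure, with weight equal to their degree. Purity implies formality; see \cite[Appendices A and B]{PV}. So Lemma \ref{formal} applies with $\Lambda=\overline{\Q}_p$. Degeneration over one field of characteristic $0$ implies it over all of them.
\end{proof}

Now let $\fg=\fsl_2$, and fix the ordering $\sigma$. Then $E=\Hom(\C^k,\C^\ell)$, and the injective maps form an open set whose quotient by $G$ is $\Gr(k,\ell)$. The restrictions of the $\cY_\bw$ with ordering $\sigma$ are the sheaves of \cite[\S3]{Web16}. Let $\cA_{\Gr}$ be the dg category that they form. By \cite[\S3.2]{Web16}, restriction induces the quotient map $e_\sigma Re_\sigma\to T^\sigma$ on cohomology. That result is stated over fields, and it follows over $\Z$ because all the groups involved are free.

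\begin{lemma}\label{grass}
Let $p$ be any prime. Let $\bO$ be the ring of integers of a finite extension $\mathbb K$ of $\Q_p$, whose residue field has more than two elements. Then $\cA_{\Gr}\otimes\bO$ is formal.
\end{lemma}

\begin{proof}
Every prime is good for $GL_\ell$, so we can apply the theorem of Achar and Riche \cite[Theorem 2.1 and \S2.3]{AR}. It identifies Bruhat-constructible perverse $\bO$-sheaves on the full flag variety with finitely generated modules over a graded algebra $A$, the Ext-algebra of the parity sheaves on the dual flag variety. The algebra $A\otimes\mathbb K$ is graded Morita equivalent to the Koszul algebra of \cite{BGS}. Its simple modules therefore have gradings for which every extension between them has total degree $0$.

Shifted pullback identifies Schubert-constructible perverse sheaves on $\Gr(k,\ell)$ with a Serre subcategory, because the fibres are smooth and simply connected. This subcategory consists of the modules over $A/AeA$ for a homogeneous idempotent $e$. Its bounded derived category is the Schubert-constructible derived category \cite[\S2]{RSW}. Pullback is injective on Ext-groups by the projective bundle formula. So extensions between simple modules over $(A/AeA)\otimes\mathbb K$ also have total degree $0$.

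The objects of $\cA_{\Gr}\otimes\bO$ are parity complexes \cite{JMW}. Schubert varieties in Grassmannians have small resolutions \cite{Zel}. Hence these objects are sums of shifts of torsion-free perverse sheaves $\mathcal E$ that are simple over both $\mathbb K$ and the residue field. Any two stable lattices in $\mathcal E\otimes\mathbb K$ are then proportional, so $\mathcal E$ is isomorphic to a graded lattice.

The derived endomorphism algebra of the sum of the $\mathcal E$ thus acquires a second grading. Its cohomology is torsion free, being a Morita model of $T^\sigma\otimes\bO$. By the rational statement above, that cohomology lies in total degree $0$. Truncating with respect to total degree shows that the algebra is formal; this is Deligne's trick, as in \cite[\S1]{RSW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Restriction to the Grassmannian gives a functor from filtered sheaves with ordering $\sigma$ to filtered modules over $\cA_{\Gr}$. On the associated graded it kills the violating projectives. By Lemma \ref{res}, it therefore sends a perfect complex over $T^\sigma$ to itself. So it preserves the filtered complex $\RHom(\bL_{\tau_1}\wedge H\Z,\bL_{\tau_2}\wedge H\Z)$.

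We may thus run the proof of Lemma \ref{formal} with $\cA_{\Gr}\otimes\bO$, which is formal by Lemma \ref{grass}. The filtration on $C^*(\cX_{\fsl_2}(K);\bO)$ splits for every prime $p$. This gives degeneration over every field. A finitely generated abelian group is determined by its completions, so we also obtain
\[H^n(\cX_{\fsl_2}(K);\Z)\cong\bigoplus_{i+j=n}\Ext^{i,j}(L_{\tau_1},L_{\tau_2}),\qquad K=\bar\tau_1\tau_2.\]
By \cite[Theorem 1.1]{Web16}, in the integral form recorded in \cite[\S1]{LeS}, the right side is Khovanov homology in homological degree $n$, up to an overall shift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sq}]
The Khovanov homology of a trefoil has a summand $\Z/2$. By Theorem \ref{main}(4), its spectrum has a mod $2$ class $u$ with $Sq^1u\ne0$. By Theorem \ref{main}(2) and the Cartan formula, $Sq^k(u^{\otimes k})$ has the nonzero K\"unneth component $(Sq^1u)^{\otimes k}$.
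\end{proof}

\begin{thebibliography}{DGLM}
\bibitem[AR]{AR} P. Achar and S. Riche, \emph{Modular perverse sheaves on flag varieties I: tilting and parity sheaves}, arXiv:1401.7245.
\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem[DGLM]{DGLM} A. Dranowski, M. Guo, A. Lauda and A. Manion, \emph{Spectral 2-actions, foams, and frames in the spectrification of Khovanov arc algebras}, arXiv:2402.11368.
\bibitem[DR]{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 6 (1976).
\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.
\bibitem[HKK]{HKK} P. Hu, D. Kriz and I. Kriz, \emph{Field theories, stable homotopy theory, and Khovanov homology}, Topology Proc. 48 (2016).
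\bibitem[HKS]{HKS} P. Hu, I. Kriz and P. Somberg, \emph{Derived representation theory of Lie algebras and stable homotopy categorification of $sl_k$}, Adv. Math. 341 (2019).
\bibitem[JLS]{JLS} D. Jones, A. Lobb and D. Sch\"utz, \emph{An $\fsl_n$ stable homotopy type for matched diagrams}, Adv. Math. 356 (2019).
\bibitem[JMW]{JMW} D. Juteau, C. Mautner and G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[Kho]{Kho} M. Khovanov, \emph{A functor-valued invariant of tangles}, Algebr. Geom. Topol. 2 (2002).
\bibitem[Kit]{Kit} N. Kitchloo, \emph{Symmetry breaking and link homologies I, II}, preprints, 2019.
\bibitem[KK]{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. 190 (2012).
\bibitem[KL]{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I, II}, Represent. Theory 13 (2009); Trans. Amer. Math. Soc. 363 (2011).
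\bibitem[LeS]{LeS} E. LePage and V. Shende, \emph{Aganagic's invariant is Khovanov homology}, arXiv:2505.00327.
\bibitem[LiS]{LiS} R. Lipshitz and S. Sarkar, \emph{A Khovanov stable homotopy type}, J. Amer. Math. Soc. 27 (2014).
\bibitem[LLS]{LLS} T. Lawson, R. Lipshitz and S. Sarkar, \emph{Khovanov homotopy type, Burnside category and products}, Geom. Topol. 24 (2020).
\bibitem[Mak]{Mak} R. Maksimau, \emph{Canonical basis, KLR algebras and parity sheaves}, J. Algebra 422 (2015).
\bibitem[MW]{MW} M. Mackaay and B. Webster, \emph{Categorified skew Howe duality and comparison of knot homologies}, arXiv:1502.06011.
\bibitem[PV]{PV} A. Polishchuk and M. Van den Bergh, \emph{Semiorthogonal decompositions of the categories of equivariant coherent sheaves for some reflection groups}, J. Eur. Math. Soc. 21 (2019).
\bibitem[Rou]{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.
\bibitem[RSW]{RSW} S. Riche, W. Soergel and G. Williamson, \emph{Modular Koszul duality}, arXiv:1209.3760.
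\bibitem[SAG]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.
\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011).
\bibitem[Web16]{Web16} B. Webster, \emph{Tensor product algebras, Grassmannians and Khovanov homology}, in Physics and mathematics of link homology, Contemp. Math. 680 (2016), 23--58.
\bibitem[Web17]{Web17} B. Webster, \emph{Knot invariants and higher representation theory}, Mem. Amer. Math. Soc. 250 (2017).
\bibitem[Web19]{Web19} B. Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, Doc. Math. 24 (2019).
\bibitem[Zel]{Zel} A. Zelevinsky, \emph{Small resolutions of singularities of Schubert varieties}, Funct. Anal. Appl. 17 (1983).
\end{thebibliography}

\end{document}
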